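\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\tM}{\widetilde M}
\newcommand{\sHom}{\mathcal H\!om}
\newcommand{\sEnd}{\mathcal E\!nd}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
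\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Abel-Jacobi Maps Associated to Quartic del Pezzo Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to\PP^1$ be a fibration in quartic del Pezzo surfaces. We determine when the intermediate Jacobian of $X$ is the maximal rationally connected quotient of the spaces of sections of large degree. This happens if $X$ is rational or birational to a cubic threefold. For a very general fibration of any other type the spaces of sections are not even uniruled, and with two types excepted they are of general type. We deduce positive results in unbounded degree on every smooth cubic threefold, and negative results on very general Fano complete intersection threefolds of index one and on cubic surface bundles.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Jacobian of a curve is the maximal rationally connected (mrc) quotient of its large symmetric powers. Harris, Roth and Starr \cite{HRS} proposed to look in the same way for the Jacobians of higher-dimensional varieties, among the mrc quotients of their spaces of rational curves. They proved that for curves of degree at most five on a smooth cubic threefold, the Abel-Jacobi map is the mrc fibration. They asked what happens on other rationally connected threefolds, and they hoped that such quotients would eventually bear on questions of rationality.

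In unbounded degree, positive answers are known for intersections of two quadrics \cite{Ca} and for sections of quadric surface bundles \cite{HT1}. These threefolds are rational. Hassett and Tschinkel \cite{HT2} then took up quartic del Pezzo fibrations, most of which are irrational, and treated sections of small degree on the simplest ones. Lehmann and Tanimoto \cite{LT} asked whether the mrc quotients of spaces of sections stabilize; see \cite{Tn} for recent work on these spaces. Counterexamples are known on certain nodal quartic double solids \cite{Vo} and on special fibrations of higher Picard number \cite{LT}, and the quotients do not stabilize on cubic fourfolds \cite{dJS}. For hypersurfaces, Starr \cite{St} computed the expected canonical class and identified the singularities of the moduli space as the obstacle to using it.

We answer the question for quartic del Pezzo fibrations $\pi:X\to\PP^1$. The quadrics containing the fibers of $\pi$ form a ruled surface $\Sigma$. The singular quadrics form a curve $\Gamma\subset\Sigma$, and their rulings form a double cover $\tG\to\Gamma$. We call $X$ \emph{nondegenerate} if $\Gamma$ is smooth and $\tG$ is connected. This forces $X$ to be smooth, and it holds whenever $X$ is smooth of Picard number two and each fiber has at most one node. The \emph{height} $h=K_{X/\PP^1}^3$ is then an even integer, at least $8$, and the intermediate Jacobian $J(X)$ has dimension $h-5$ \cite{HT2}. For each $h\geq12$ there is a single family \cite{HT3}. Let $\Sec_d(X)$ be the space of sections whose normal bundle has degree $d$.

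\begin{thm}\label{main}
Let $X$ be a nondegenerate quartic del Pezzo fibration of height $h$, and let $d\gg0$. Then $\Sec_d(X)$ is nonempty and each of its irreducible components $N$ has dimension $d+2$. Moreover:
\begin{enumerate}
\item If $h\leq12$, then $\Sec_d(X)$ is smooth and irreducible, and the Abel-Jacobi map $u:\Sec_d(X)\to J(X)$ is dominant and is the mrc fibration.
\item If $h=14$ or $16$ and $X$ is very general, then $N$ is not uniruled.
\item If $h\geq18$, then $N$ is not uniruled. It is of general type if $h\geq22$, and also if $h=18$ or $20$ and $X$ is general.
\end{enumerate}
\end{thm}

The dividing line has a birational meaning. If $h\leq12$, then $X$ is rational or birational to a cubic threefold \cite{HT3}. If $h\geq14$ it is neither: it is irrational \cite{Al}, and $J(X)$ is an indecomposable Prym variety of dimension at least nine \cite{Mu}. So, leaving aside special fibrations of heights $14$ and $16$, \emph{the intermediate Jacobian is the mrc quotient exactly when $X$ is rational or birational to a cubic threefold}. In all other cases the space of sections is its own mrc quotient.

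Height ten gives a version of the theorem of \cite{HRS} in unbounded degree. It concerns rational curves with an incidence condition; we do not treat the full spaces of rational curves on a cubic threefold.

\begin{cor}\label{cubic}
Let $Y$ be a smooth cubic threefold, $\ell\subset Y$ a general line, and $Q\subset Y$ a smooth conic coplanar with $\ell$. For $e\gg0$, the smooth rational curves of degree $e$ on $Y$ which miss $\ell$ and meet $Q$ in a scheme of length $e-1$ form an irreducible variety of dimension $e+1$. Its Abel-Jacobi map to $J(Y)$ is dominant and is the mrc fibration.
\end{cor}

The negative results pass to other threefolds by deformation.

\begin{cor}\label{fano}
In each of the following cases, for all large degrees, the space of curves has a component whose general member is free and which has the stated property.
\begin{enumerate}
\item Rational curves on a very general quartic threefold, or on a very general $(2,3)$ complete intersection in $\PP^5$: general type.
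\item Rational curves on a very general intersection of three quadrics in $\PP^6$: not uniruled.
\item Sections of a very general hypersurface of bidegree $(m,3)$ in $\PP^1\times\PP^3$, with $m\geq2$: general type.
\end{enumerate}
\end{cor}

Our method is to compactify the space of sections by a moduli space of modules over the even Clifford algebra on $\Sigma$. The construction uses spinor sheaves \cite{Ku,Ad}. It is a relative form of the known description of a quartic del Pezzo surface as a moduli space of parabolic bundles \cite{Cg}; see \cite{ABB} for the corresponding statement on derived categories. The canonical class of the compactification is governed by the divisor $2K_\Sigma+\Gamma$, which is effective exactly when $h\geq14$.

This part of the argument is modeled on Li's work \cite{Li} on moduli of sheaves. Related moduli spaces are studied in \cite{CK} and in \cite{LLPZ}, where Abel-Jacobi maps with Fano fibers appear. For $h\geq18$ we do not analyze the singularities. We show instead that very negative discrepancies would produce a very negative quotient of the tangent bundle of a resolution, and we use that quotient to compensate for them.

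\subsection{Notation}

We work over $\CC$. Birational properties of a variety refer to a smooth projective model. We write $\equiv$ for numerical equivalence, and $A\succeq B$ if $A-B$ is pseudo-effective. The bound implicit in $d\gg0$ depends on $X$.

\section{Review of Modules over Orders}\label{orders}

\subsection{Rank one modules}

Let $S$ be a smooth projective rational surface and $\Gamma\subset S$ a smooth curve. Put $H=2K_S+\Gamma$. By an \emph{order} we mean a sheaf of algebras $\cA$ which is Azumaya away from $\Gamma$, has generic fiber $M_2(D)$ for a quaternion algebra $D$, and is \'etale locally along $\Gamma$ isomorphic to $M_2(\Lambda_0)$. Here
\[
\Lambda_0=\begin{pmatrix}\OO&\OO\\ z\OO&\OO\end{pmatrix},
\]
and $z$ is a local equation of $\Gamma$. We recall the standard properties of such orders; see \cite{CI}.

The radical $\cJ$ of $\cA$ along $\Gamma$ is an invertible bimodule, with $\cJ^2=\cA(-\Gamma)$ and $\cA^\vee=\cJ^{-1}$. We have $\cA/\cJ=\nu_*\sEnd(U)$, where $\nu:\tG\to\Gamma$ is an \'etale double cover and $U$ is a rank two bundle. Conjugation by $\cJ$ induces the involution $\iota$ of $\tG$. \emph{We always assume that $\tG$ is connected.} Then $D$ is a division algebra, and it remains one over any extension of $\CC$. Reflexive $\cA$-modules are locally projective, and Serre duality reads
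\[
\Ext^i(E,F)^\vee=\Ext^{2-i}(F,\cJ^{-1}\otimes E(K_S)).
\]

A \emph{rank one module} is a torsion free coherent left $\cA$-module $E$ with simple generic fiber. It has rank $8$ over $\OO_S$, and any nonzero map between two such modules is injective. If $E$ is locally projective, then $\sEnd_\cA(E)=\OO\oplus\fg$ is \'etale locally $\Lambda_0$ along $\Gamma$. The trace free part $\fg=\fg_E$ has rank three and $c_1(\fg)=-\Gamma$, and the trace form gives $\fg\subset\fg^\vee\subset\fg(\Gamma)$.

The reduced norm is anisotropic. It takes values in $\OO$ on $\fg$ and in $\OO(\Gamma)$ on $\fg^\vee$. More quadratic forms than that of the target's dimension are needed to cut out the origin in a larger space, so for a line bundle $L$,
\begin{equation}\label{norm}
h^0(\fg\otimes L)\leq h^0(L^2),\qquad h^0(\fg^\vee\otimes L)\leq h^0(L^2(\Gamma)).
\end{equation}
Passing to the double dual, we get $\dim\Ext^2(E,E)\leq h^0(H)$ for every rank one module $E$.

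By \cite[\S\S1--3]{HS}, rank one modules with given Chern classes have a projective moduli scheme, with tangent space $\Ext^1(E,E)$ and obstructions in $\Ext^2(E,E)$. A universal family exists on a principal $\mathrm{PGL}$-bundle over it. In particular any map to it from a smooth curve $B$ is induced by a family on $B\times S$. We will also use the reason for its separatedness. Since $D$ remains a division algebra on $\{b\}\times S$, \emph{lattices in a simple module at the generic point of $\{b\}\times S$ are unique up to scalars}.

For a module $E$, or a family, define a perfect complex $\cL$ of rank one on $\tG$ by $(\cA/\cJ)\otimes^{\mathbf L}_\cA E=U\otimes\cL$, and put
\[
a(E)=\det\cL\in\Pic(\tG).
\]
The filtration of $E|_\Gamma$ by $\cJ$ shows that $c_1(E)$ determines the fourth power of the norm of $a(E)$. So on a connected family $a$ takes values in a translate $P$ of the Prym variety, of dimension $g(\Gamma)-1$.

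\subsection{Restriction to curves}

Let $\gamma\subset S$ be a smooth curve transverse to $\Gamma$. The restriction of a locally projective $E$ to $\gamma$ is Morita equivalent to a rank two bundle on the orbifold curve obtained by taking square roots at $\gamma\cap\Gamma$. The two characters at an orbifold point correspond to the two points of $\tG$ above it, and both occur. If this bundle is $\Lambda\oplus\Lambda'$, then $\fg|_\gamma=\OO\oplus\sHom(\Lambda,\Lambda')\oplus\sHom(\Lambda',\Lambda)$. The last two summands are line bundles on $\gamma$ whose degrees add up to $-\Gamma\cdot\gamma$.

The next two lemmas allow tangencies.

\begin{lem}\label{flag}
Let $\gamma\to S$ be a nonconstant map from a smooth connected projective curve, with image other than $\Gamma$. Consider a family, over a variety $B$, of locally projective rank one modules $E$ together with nonzero nilpotent sections $\phi$ of a fixed twist of $\fg|_\gamma$. At a general point $b\in B$, the Kodaira-Spencer map $T_bB\to H^1(\gamma,\fg|_\gamma/\phi^\perp)$ is zero.
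\end{lem}

\begin{proof}
Locally on $\gamma$, with coordinate $v$, the algebra $\sEnd(E)|_\gamma$ is $\left(\begin{smallmatrix}\OO&\OO\\ v^m\OO&\OO\end{smallmatrix}\right)$ for some $m\geq0$. The kernel of $\phi$ is a line in $\OO^2$, and $\phi^\perp$ is its stabilizer in $\fg|_\gamma$. Over $\CC[[v]]$ the units of this algebra have finitely many orbits on lines: $(1:x)$ is classified by $\min(\operatorname{ord}x,m)$, and $(y:1)$ is equivalent to $(1:1)$. After shrinking $B$, the family of pairs $(E|_\gamma,\ker\phi)$ is therefore locally trivial on $\gamma$. So its Kodaira-Spencer class lifts to $H^1(\phi^\perp)$.
\end{proof}

\begin{lem}\label{restr}
Let $\gamma\neq\Gamma$ be a smooth connected curve in $S$. Let $E$ be a general point of a component of the moduli scheme, and suppose that $E$ is locally projective with $H^2(\fg(-\gamma))=0$.
\begin{enumerate}
\item If $\gamma$ is rational and $\Gamma\cdot\gamma\leq3$, then $H^1(\fg|_\gamma)=0$.
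\item If $\gamma$ has genus at least two, then $H^0(\fg|_\gamma)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The moduli scheme is smooth at $E$, and its tangent space surjects onto $H^1(\fg|_\gamma)$. A nonzero nilpotent section $\phi$ of $\fg^\vee\otimes K_\gamma$ would embed $\fg|_\gamma/\phi^\perp$ in $K_\gamma$, so that this quotient would have nonzero $H^1$. By Lemma \ref{flag} there is no such section. In case (1) every section is nilpotent, because its norm lies in $H^0(2K_\gamma+\Gamma)=0$. Now apply Serre duality.

In case (2), let $\psi$ be a nonzero section of $\fg|_\gamma$. Multiplying by a one-form shows that $\psi$ is not nilpotent, so its norm is a nonzero constant. Then $\ad\psi$ is an automorphism of the rank two summand $\psi^\perp$, and $H^1(\psi^\perp)\neq0$ by Riemann-Roch. But $\psi$ deforms with $E$, so $\ad\psi$ kills $H^1(\fg|_\gamma)$.
\end{proof}

\subsection{Generic vanishing}

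The following is the analogue for orders of the generic smoothness theorem of Donaldson, Friedman and Zuo \cite[Chapter 9]{HL}.

\begin{prop}\label{vanish}
For each line bundle $L$ on $S$ there is an $n_0$ with the following property. If $N$ is a subvariety of the moduli scheme consisting of locally projective modules, and $\dim N\geq1-\chi(E,E)\geq n_0$, then $H^0(\fg_E\otimes L)=0$ for general $E\in N$.
\end{prop}

\begin{proof}
We write $c$ for various constants depending only on $\cA$ and $L$. Suppose that the general $E$ has a nonzero section $\phi$. After removing divisorial zeros, and so replacing $L$ by one of finitely many line bundles, we may assume that the zero scheme $Z$ of $\phi$ is finite. Let $\delta\in H^0(L^2)$ be the norm of $\phi$. It is nonzero and lies in the ideal of $Z$.

Fixing $\delta$ imposes at most $h^0(L^2)$ conditions. So we obtain a family of pairs $(E,\phi)$ with constant $\delta$ whose Kodaira-Spencer map, at a general point, has an image $T\subset H^1(\fg)$ of codimension at most $c$. Here we have used \eqref{norm} to bound $h^2(\fg)$.

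We first bound the length of $Z$. Let $\gamma$ be the normalization of a component $\bar\gamma$ of $\{\delta=0\}$, and let $\mathfrak n\subset\fg|_\gamma$ be the line subbundle generated by $\phi$. We claim that $\deg\mathfrak n\leq c$. If $\gamma=\Gamma$, this holds because $\sEnd(E)|_\Gamma$ is an extension of direct images of line bundles on $\tG$ of fixed degrees.

If $\gamma\neq\Gamma$, then $\phi|_\gamma$ is nilpotent, and the trace form embeds $\fg|_\gamma/\phi^\perp$ in $\mathfrak n^{-1}$. The resulting map $H^1(S,\fg)\to H^1(\gamma,\mathfrak n^{-1})$ kills $T$ by Lemma \ref{flag}. Its cokernel has dimension at most $h^2(\fg(-\bar\gamma))\leq c$. So $h^1(\mathfrak n^{-1})\leq c$, which proves the claim.

Thus $\phi$ has at most $c$ zeros on each $\gamma$. At each point of $Z$, intersect $\{\delta=0\}$ with a general local function in the ideal of $Z$. This gives $\operatorname{length}Z\leq c$.

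Since $\phi$ deforms along $T$, the map $\ad\phi:H^1(\fg)\to H^1(\fg\otimes L)$ kills $T$. We factor it as
\[
\fg\xrightarrow{\ \wedge\phi\ }{\textstyle\bigwedge^2}\fg\otimes L\xrightarrow{\ [\,,\,]\ }\fg\otimes L.
\]
By the Koszul complex, the first map has kernel $L^{-1}$. Its cokernel is an extension of $I_Z\otimes L^2(-\Gamma)$ by a sheaf of the same length as $Z$. The second map is injective, and its cokernel is a line bundle of fixed degree on $\Gamma$. Hence the kernel of $\ad\phi$ on $H^1(\fg)$ has dimension at most $c$. It follows that $1-\chi(E,E)\leq h^1(\fg)\leq c$.
\end{proof}

\section{Sections and Clifford Modules}\label{sections}

Let $C=\PP^1$. The fibration $X\subset\PP V$ is defined by a map $q:\Sym^2V\to W$, where $V$ and $W$ are bundles on $C$ of ranks five and two, and $\PP V$ parametrizes lines in $V$. We twist so that $\deg V=\deg W=w$. Then $-K_{X/C}=\OO_X(1)$ and $h=2w$. The words \emph{general} and \emph{very general} refer to the choice of $q$ when $V$ and $W$ are balanced, as in \cite[\S4]{HT2}.

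Let $p:\Sigma\to C$ be the ruled surface of rank one quotients $W\to\OO(\xi)$, and let $f$ be the class of a fiber. Then $q$ is a quadratic form on $p^*V$ with values in $\OO(\xi)$, and $\Gamma=\{\det q=0\}$. We have
\[
\Gamma\sim5\xi-2wf,\qquad g(\Gamma)=h-4,\qquad H=2K_\Sigma+\Gamma\sim\xi-4f.
\]
Write $W=\OO(w_1)\oplus\OO(w_2)$ with $w_1\geq w_2$, and let $\sigma\sim\xi-w_1f$ be a minimal section of $\Sigma$. Since $r=\Gamma\cdot\sigma=3w_2-2w_1$ is nonnegative, the possibilities are these.
\[
\begin{array}{c|ccccccc}
h&8&10&12&14&16&18&20\\ \hline
(w_1,w_2)&(2,2)&(3,2)&(3,3)&(4,3)&(4,4)&(5,4)&(5,5)\text{ or }(6,4)\\
r&2&0&3&1&4&2&5\text{ or }0
\end{array}
\]
For $h\geq22$ we have $w_2\geq5$. So no multiple of $H$ is effective for $h\leq12$, and $H\sim\sigma$ for $h=14,16$. For $h\geq18$, $H$ is big and base point free, and it is ample when $w_2\geq5$.

Let $\cA$ be the even Clifford algebra of $q$ and $\cA_1$ the odd Clifford bimodule \cite{Ku}. The latter is filtered by $V$, $\bigwedge^3V(-\xi)$ and $\bigwedge^5V(-2\xi)$. Since $\Gamma$ is smooth, $q$ is \'etale locally $\langle1,1,1,1,z\rangle$ along $\Gamma$. It is isotropic at the generic point by the Tsen-Lang theorem. Therefore $\cA$ is an order, with double cover $\tG$.

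A section $s\in\Sec_d(X)$ is an isotropic line subbundle $L\cong\OO(-d)$ of $V$. Define
\[
E_s=\cA\cdot L\subset\cA_1,\qquad T_s=s^*T_{X/C}.
\]

\begin{prop}\label{spinor}
The module $E_s$ is locally projective of rank one, with $c_1(E_s)=4(w-d)f-8\xi$. The morphism $s\mapsto E_s$ is injective. Moreover
\[
p_*\fg=0,\qquad R^1p_*\fg\cong T_s,\qquad \det T_s\cong L^{-1}.
\]
In particular $\Ext^i(E_s,E_s)\cong H^{i-1}(T_s)$ for $i=1,2$, and $1-\chi(E_s,E_s)=d+2$.
\end{prop}

\begin{proof}
Since $X$ is smooth, $s$ meets each fiber at a smooth point. So $L$ is nowhere in the kernel of a quadric of the pencil. Locally a generator $x$ of $L$ belongs to a hyperbolic pair $x,y$, and $E_s\cong\cA xy$ with $xy$ idempotent. Thus $E_s$ is locally projective of rank $8$. Its endomorphisms are given by the even Clifford algebra of $G=L^\perp/L$, acting on the right. It is filtered by the bundles $L\otimes\bigwedge^{2i}(V/L)(-i\xi)$, which gives $c_1(E_s)$.

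We have $\det G=\det V(-\xi)$ and $K_{\Sigma/C}=\det W(-2\xi)$. Hence
\[
\fg\cong{\textstyle\bigwedge^2}G(-\xi)\cong G^\vee\otimes K_{\Sigma/C}.
\]
Push forward the sequence $0\to G\to V/L\to L^{-1}(\xi)\to0$. The resulting map $V/L\to L^{-1}\otimes W$ is the derivative of $q$, which is surjective. So $p_*G=T_s\otimes L$ and $R^1p_*G=0$, and also $\det T_s=L^{-1}$. Relative duality gives $p_*\fg=0$ and $R^1p_*\fg=T_s^\vee\otimes L^{-1}\cong T_s$.

For injectivity, restrict to a fiber $\Sigma_t$. There $H^0(\cA_1)=V_t$. For $v\in V_t$ we have $vx=0$ only if $v\in\CC x$. So $H^0(E_s|_{\Sigma_t})$ is spanned by $x$, and $\CC x$ is the set of those $v$ for which $V_t\cdot v\subset\cA(\xi)$ annihilates this section. Thus $E_s$ determines $s(t)$.
\end{proof}

The construction and the formulas make sense for any map from a base to the smooth locus $X^\circ$ of $\pi$.

\begin{cor}\label{comp}
For $d\gg0$, $\Sec_d(X)$ is nonempty. Each component $N$ has dimension $d+2$, has free general member, and is birational to a component $M$ of the moduli scheme of rank one modules. For any fixed line bundle $L$ on $\Sigma$ and $d\gg0$, the general $E\in M$ has $H^2(\fg\otimes L)=0$.
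\end{cor}

\begin{proof}
There is a free section \cite{GHS}, \cite[IV.6]{Ko}. Attaching free conics and twisted cubics in fibers and smoothing gives sections of all large degrees. Every component has dimension at least $d+2$. Since $\fg^\vee\subset\fg(\Gamma)$, Proposition \ref{vanish} and Serre duality give the vanishing. Taking $L=\OO(-f)$ shows that the general $s$ is free. So both spaces are smooth of dimension $d+2$ at $s$, and the injective map $s\mapsto E_s$ is an open immersion near $s$.
\end{proof}

\section{Determinant Line Bundles}\label{det}

Let $\cA$ be an order on $S$. Let $M$ be a component of the moduli scheme whose general point is locally projective. If $\cE$ is the local universal family, the perfect complex $\cK=R\sHom_\cA(\cE,\cE)$ descends to $M\times S$. It splits as $\OO\oplus\cK_0$, and $c_1(\cK)=-\Gamma$. Let $\rho$ be the projection to $M$, and put
\[
\lambda(L)=\det R\rho_*(\cK\otimes L),\qquad\lambda=\lambda(\OO),\qquad\mu(L)=\lambda-\lambda(L).
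\]
Where $\Ext^2(E,E)$ vanishes, $\lambda$ is the canonical class. For a smooth projective curve $B\to M$, Grothendieck-Riemann-Roch on $B\times S$ gives
\[
\mu(L)\cdot B=-\ch_2(\cK)\cdot L.
\]
So $\mu$ is additive up to numerical equivalence. It is the analogue of Donaldson's map.

\begin{lem}\label{nef}
If $L$ is nef, so is $\mu(L)$.
\end{lem}

\begin{proof}
We may assume that $L$ is ample. Let $\cE$ be a family on $B\times S$, let $Q=\cE^{\vee\vee}/\cE$, and let $\mathcal G=\sEnd_\cA(\cE^{\vee\vee})$. Consider the generic point of a curve in the support of $Q$. There $R\sHom(\cE^{\vee\vee},Q)$ and $R\sHom(Q,\cE^{\vee\vee})$ lie in degrees $0$ and $2$ respectively, and $R\sHom(Q,Q)$ has Euler characteristic zero. So $\ch_2(\mathcal G)-\ch_2(\cK)$ is effective, and it suffices to show that $\Delta(\mathcal G)\cdot L\geq0$. Here $\Delta(\mathcal G)=c_1^2-8\ch_2$, and $c_1^2\cdot L=0$.

Use the polarization $\omega=L+\epsilon(\{b\}\times S)$. If the maximal destabilizing subsheaf of $\mathcal G$ had positive slope, its product with itself would vanish. This is impossible in a division algebra. So all Harder-Narasimhan slopes of $\mathcal G$ lie between $-\Gamma\cdot\omega^2=-2\epsilon\,\Gamma\cdot L$ and $0$. Bogomolov's inequality and the Hodge index theorem give \cite[Theorem 5.1]{La}
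\[
\omega^3\,(\Delta(\mathcal G)\cdot\omega)\geq-16(\mu_{\max}-\mu_{\min})^2.
\]
The right side is $O(\epsilon^2)$, while $\omega^3=3\epsilon L^2$. Let $\epsilon\to0$.
\end{proof}

\begin{prop}\label{canon}
We have $4\lambda\equiv\mu(H)+\theta$, where $\theta$ is nef and is numerically trivial on the fibers of $a:M\to P$.
\end{prop}

\begin{proof}
Consider a family on $B\times S$. Put $\cK_i=R\sHom(\cE,\cJ^i\otimes\cE)$, and let $\lambda_i(L)$ be the degree of $\det R\rho_*(\cK_i\otimes L)$. Then $\cK_{i+2}=\cK_i(-\Gamma)$ and $\cK_0^{\vee}=\cK_{-1}$. (In this proof only, $\cK_0$ denotes $\cK$ itself.) Serre duality gives
\[
\lambda_0(\OO)=-\lambda_1(K_S+\Gamma).
\]

On $B\times\tG$, write $\ch(\cL)=e^c(1-z)$ with $z$ of degree two. The class $\iota^*c-c$ is orthogonal to the fibers of both projections. So $\theta=-\frac12(\iota^*c-c)^2$ is nonnegative by the Hodge index theorem. It vanishes if $a$ is constant on $B$.

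The cone of $\cK_1\to\cK_0$ is $\nu_*(\cL^\vee\otimes\cL)$. The cone of $\cK_2\to\cK_1$ is the direct image of $\cL^\vee\otimes\iota^*\cL$, twisted by a line bundle from $\tG$. By Riemann-Roch, for every $L$,
\[
\lambda_0(L)-\lambda_1(L)=-2z,\qquad\lambda_1(L)-\lambda_2(L)=-2z-\theta.
\]
Adding these gives $\mu(\Gamma)\cdot B=4z+\theta$. The first equation and duality give $2\lambda\cdot B=\mu(K_S+\Gamma)\cdot B-2z$. Now eliminate $z$.
\end{proof}

For the rest of this section $S=\Sigma$, and $M$ is as in Corollary \ref{comp} with $d\gg0$. Bigness and pseudo-effectivity are understood on a resolution of $M$.

\begin{lem}\label{big}
The class $\mu(f)$ is big.
\end{lem}

\begin{proof}
The inclusion $\OO(-d)\subset V$ defines an injective map $j:N\to\PP H^0(V(d))$. Let $B\to M$ be a curve meeting the open set of sections, with family $\cE$. We show that $\mu(f)\cdot B=\deg j^*\OO(1)$. Such curves span the numerical classes of curves on a resolution, so this proves the lemma.

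Extend $j$ to $B$. We get a map $j^*\OO(-1)\boxtimes\OO(-d)\to V$ on $B\times C$ with finitely many zeros. Away from the zeros it defines a map to $X$. The image lies in $X^\circ$, because on each $\{b\}\times C$ the map extends to a section. So Proposition \ref{spinor} gives a locally projective module $\cE'$ outside finitely many curves $\{b\}\times\Sigma_t$.

By uniqueness of lattices, $\cE$ and $\cE'$ agree in codimension one, up to a line bundle from $B$. Hence they agree on $B\times\Sigma_t$ for general $t$, where both are locally projective. There $\mu(f)\cdot B=\deg R^1p_*\fg=\deg j^*\OO(1)$, by Proposition \ref{spinor}.
\end{proof}

\begin{lem}\label{sigma}
Suppose that $\sigma$ meets $\Gamma$ transversally in $r\leq2$ points. If $r=0$, suppose that $\fg|_\sigma$ is trivial for general $E\in M$. Then $\mu(\sigma)\succeq0$.
\end{lem}

\begin{proof}
We have $\mu(\sigma)\equiv-\det R\rho_*(\cK|_\sigma)$. We first find an ideal $I\subset\cA|_\sigma$ of finite colength such that $\sHom(E|_\sigma,I\otimes E|_\sigma)\cong\OO(-1)^4$ for general $E$. If $r=0$, take the ideal of a point.

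If $r=1$ or $2$, then $E|_\sigma$ is a sum of two orbifold line bundles, since there are at most two orbifold points. Lemma \ref{restr} shows that the off-diagonal summands of $\fg|_\sigma$ have degrees $(0,-1)$ if $r=1$, and $(-1,-1)$ if $r=2$. For $r=2$, take for $I$ the radical at one of the two points. For $r=1$, take the appropriate one of the two ideals strictly between the radical and its square.

The complex $R\rho_*R\sHom(\cE|_\sigma,I\otimes\cE|_\sigma)$ has amplitude $[0,1]$ and is generically acyclic. So the inverse of its determinant is effective. If $r=0$, this determinant differs from that of $R\rho_*(\cK|_\sigma)$ by the determinant of $\cK$ at a point, which is numerically trivial. If $r>0$, it differs by classes $\det\cL_y-\det\cL_x$ with $x,y\in\tG$. These are numerically trivial because $\tG$ is connected.
\end{proof}

\section{Heights Eight, Ten and Twelve}

This section proves part (1) of Theorem \ref{main}. We first reduce it to a statement about the map $a$, and then treat the three heights.

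\subsection{Irreducibility and the Abel-Jacobi map}

Let $\cA$ be an order on $S$. For $x\in\tG$, let $k_x$ be the corresponding simple module.

\begin{lem}\label{num}
For rank one modules $E$ and $E'$, the class $c_1(E')-c_1(E)$ is divisible by $4$. If it is zero, then $[E']=[E]+m[k_x]$ in the rational Grothendieck group modulo algebraic equivalence, for some integer $m$. In that case $\chi(E',E')=\chi(E,E)+2m$.
\end{lem}

\begin{proof}
The two modules are generically isomorphic. At the generic point of a curve $Z$ there is a unique simple module; for $Z=\Gamma$ this uses the connectedness of $\tG$. It has length $4$ over $\OO$, and it is half of $E|_Z$. So $[E']-[E]=\frac12\sum m_Z[E|_Z]$ modulo modules of finite length, and $c_1(E')-c_1(E)=4\sum m_ZZ$.

If this class vanishes, the sum is itself a rational combination of modules of finite length. Each of those is algebraically equivalent to a multiple of $[k_x]$. Finally, $\chi(E,k_x)=\chi(k_x,E)=1$ and $\chi(k_x,k_x)=0$. So $m=\chi(E,E')-\chi(E,E)$ is an integer, and the formula follows.
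\end{proof}

Let $M(c,n)$ be the moduli scheme of rank one modules with $c_1=c$ and $1-\chi(E,E)=n$. The connectedness argument below is that of \cite[\S4]{KLS}.

\begin{lem}\label{conn}
Suppose that no multiple of $H$ is effective and $n\geq1$. Then $M(c,n)$, if nonempty, is smooth and connected of dimension $n$.
\end{lem}

\begin{proof}
Let $E,E'\in M(c,n)$. A nonzero map $E'\to\cJ^{-1}\otimes E(K_S)$ would make $4H$ effective. So $\Ext^2(E,E')=0$, which gives smoothness. Also $\Hom(E,E')=0$ unless $E\cong E'$.

Let $F$ be a general point of a component $M$, and suppose that $G\in M(c,n)$ lies outside $M$. Choose a smooth alteration of $M$ carrying a family $\cE$. On it, $R\Hom(G,\cE)[1]$ is a bundle of rank $n-1$, so $c_n=0$. On the other hand, $R\Hom(F,\cE)$ is a two-term complex of bundles whose differential fails to be injective exactly on the nonempty finite set over $F$. By the Thom-Porteous formula, $R\Hom(F,\cE)[1]$ has $c_n>0$. By Lemma \ref{num} the two complexes have the same rational Chern classes, a contradiction.
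\end{proof}

Now let $h\leq12$. By Proposition \ref{spinor} and Lemma \ref{conn}, $\Sec_d(X)$ is smooth, and it is an open subset of a smooth connected $M=M(c,d+2)$.

\begin{prop}\label{aj}
For $d\gg0$, the map $a:M\to P$ is surjective with connected fibers. If its general fiber is rationally connected, then $u$ is dominant and is the mrc fibration.
\end{prop}

\begin{proof}
Fix a section $s_0$ of each parity, and write $d=\deg T_{s_0}+2m$. For general $x_1,\dots,x_m\in\tG$, the kernel of $E_{s_0}(-mf)\to\bigoplus k_{x_i}$ lies in $M$, by Proposition \ref{spinor} and Lemma \ref{num}. Its image under $a$ is a fixed translate of $\sum(\iota x_i-x_i)$. The map $\iota-1$ from $\Pic^0(\tG)$ onto the Prym variety has connected kernel $\nu^*\Pic^0(\Gamma)$. So for $m\gg0$ we have a rational map $\Sym^m\tG\dashrightarrow M$ whose composite with $a$ is dominant with irreducible general fiber. This forces the finite part of the Stein factorization of $a$ to have degree one.

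Applying the construction of Section \ref{sections} to $X^\circ\to C$ gives a line bundle on $X^\circ\times_C\tG$ whose restriction along $s$ is $a(E_s)$. The closure of a divisor representing it is a codimension two cycle on $X\times\tG$, and this correspondence sends $[s]$ to $a(E_s)$. Correspondences are compatible with Abel-Jacobi maps, so $a$ factors through $u$. If the general fiber of $a$ is rationally connected, $u$ is constant on it. Then $u$ and $a$ have the same general fibers. Since $\dim P=h-5=\dim J(X)$, the map $u$ is dominant.
\end{proof}

\subsection{Height ten}

Here $\Sigma$ is the blowup of $\PP^2$ at a point $o$ outside the quintic $\Gamma$, and $\sigma$ is the exceptional curve. The reflexive extension $\bar\cA$ of $\cA|_{\Sigma\setminus\sigma}$ to $\PP^2$ is Azumaya at $o$, by purity. So it is an order, and $2K_{\PP^2}+\Gamma=-\ell$, where $\ell$ is the class of a line.

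Near $\sigma$, locally projective rank one modules are Morita equivalent to rank two bundles. By Lemma \ref{restr}, a general $E\in M$ has type $(i,i)$ or $(i,i-1)$ on $\sigma$. We call these the even and the odd case. Let $\bar E$ be the reflexive extension of $E|_{\Sigma\setminus\sigma}$, and let $\bar M$ be the moduli space containing it.

In the even case, $E$ is the pullback of $\bar E$, twisted by a multiple of $\sigma$. In the odd case it is the elementary modification of such a pullback along $\sigma$, determined by a point of $\PP(\bar E_o)=\PP^1$. So $M$ is birational to $\bar M$ in the even case, and to a $\PP^1$-fibration over $\bar M$ in the odd case. These maps commute with $a$. It remains to treat the fibers of $a:\bar M\to P$.

Tensoring with $\OO(1)$ and with $\cJ$ changes $c_1$ by $8\ell$ and by $-20\ell$. Both operations preserve $\cK$ and the fibers of $a$. By Lemma \ref{num}, all the spaces $\bar M$ of a given dimension are thus identified, and all their dimensions have the same parity. Now $\dim\bar M$ is $d+2$ in the even case and $d+1$ in the odd case. So the parity of $d$ determines the case, and every $\bar M$ of large dimension occurs in an even case.

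In the even case, the classes $\mu(\ell)$ on $M$ and on $\bar M$ agree on a common resolution. Indeed their degrees on a curve $B$ can be computed on the product of $B$ with a general line, where the two families agree by uniqueness of lattices. On $M$ we have $\mu(\ell)=\mu(f)+\mu(\sigma)$, which is big by Lemmas \ref{big} and \ref{sigma}. So $\mu(\ell)$ is big on $\bar M$, and it is nef by Lemma \ref{nef}.

A general fiber $\Phi$ of $a:\bar M\to P$ is smooth and connected. By Proposition \ref{canon}, $-4K_\Phi\equiv\mu(\ell)|_\Phi$, which is nef and big. Hence $\Phi$ is rationally connected \cite{Zh}.

\subsection{Heights eight and twelve}

Here $\Sigma=\PP^1\times\PP^1$. Let $p'$ be the second projection. Its fibers $\gamma$ meet $\Gamma$ in $r=2$ or $3$ points. We will show that the mrc quotient of $M$ has dimension at most $h-5$. Since $a$ factors through it and has connected fibers, it will follow that $a$ is the mrc fibration.

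Say that a locally projective $E$ \emph{jumps} on $\gamma$ if $H^1(\fg|_\gamma)\neq0$. Since $H+2\gamma$ is not effective, \eqref{norm} shows that $H^1(\fg)\to H^1(\fg|_\gamma)$ is always surjective. By Lemma \ref{restr}, a general $E\in M$ jumps on finitely many fibers, and none of them is tangent to $\Gamma$.

Suppose that $E$ jumps on a transverse fiber. A nonzero section of $\fg^\vee\otimes K_\gamma$ is nilpotent. Its kernel $\Lambda\subset E|_\gamma$ has quotient $\Lambda'$ with $\sHom(\Lambda,\Lambda')=\OO(-k)$ and $k\geq2$. Then $\sHom(\Lambda',\Lambda)=\OO(k-r)$ has no $H^1$, so $E|_\gamma=\Lambda\oplus\Lambda'$. This isomorphism class has codimension $k-1$ in its deformation space. By surjectivity of restriction and generic smoothness, a general $E$ has only jumps with $k=2$, and at each of them the family $E|_{\gamma_t}$ is transverse to the jumping locus.

When $k=2$, the orbifold degree of $\Lambda$ is fixed. So $\Lambda$ is determined by its characters, that is, by a lifting of $\gamma\cap\Gamma$ to $\tG$. The degree selects half of the $2^r$ liftings. As $\gamma$ varies, these form a cover of $\PP^1$ of degree $2^{r-1}$, with smooth completion $T$. If $r=2$, let $T'$ be the smooth curve given by the other half. If $r=3$, let $T'=\PP^1$.

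The monodromy of $\tG\to\PP^1$ lies in the Weyl group $W(D_r)$, and the anti-invariant part of the permutation representation is the reflection representation. The latter has no invariants under the monodromy. It is also the sum of the reduced permutation representations of $T$ and $T'$. Hence $T$ and $T'$ are connected, and
\begin{equation}\label{genus}
g(T)+g(T')=\dim P=h-5.
\end{equation}
These are the classical constructions of Mumford \cite{Mu} and Recillas.

Let $\gamma_1,\dots,\gamma_n$ be the jumping fibers of a general $E$, and put $E_0=\ker(E\to\bigoplus\Lambda'_i)$. Then $E_0|_{\gamma_i}$ is an extension of $\Lambda_i$ by $\Lambda'_i$. Its class is the Kodaira-Spencer class of the family $E|_{\gamma_t}$, which is nonzero by transversality. So $E_0$ does not jump at all. We recover $E(-\sum\gamma_i)$ as the kernel of surjections $E_0\to\Lambda_i$. For given $E_0$ and $\Lambda_i$, these range over an open subset of a projective space of constant dimension $3-r$.

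Therefore $M$ is dominated by a fibration with rational fibers over an open subset of $M_0\times\Sym^nT$. Here $M_0$ is the open set of locally projective modules without jumps, in the moduli space of $E_0$. That space is irreducible if its dimension is positive, by Lemma \ref{conn}; otherwise we take $M_0$ to be the point $E_0$.

For $E_0\in M_0$, the algebra $p'_*\sEnd(E_0)$ is a domain of rank $4-r$. It is thus the structure sheaf of an integral curve $T_0$, and $\Ext^1(E_0,E_0)=H^1(\OO_{T_0})$. If $r=3$, then $T_0=\PP^1$. If $r=2$, a general point of $T_0$ is a summand of $E_0|_\gamma$. The two summands have equal degrees, which differ from $\deg\Lambda$ by $\frac12$. So in both cases the normalization of $T_0$ is $T'$.

Twisting $E_0$ by line bundles on $T_0$ gives an \'etale map $\Pic^0(T_0)\to M_0$. The group $\Pic^0(T_0)$ is an extension of the Jacobian of $T'$ by a connected affine group. By \cite{GHS} and \eqref{genus}, the mrc quotient of $M$ has dimension at most $h-5$. This completes the proof of Theorem \ref{main}(1).

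\section{Heights Fourteen and Sixteen}

Here $H\sim\sigma$. We have $V=\OO(2)^2\oplus\OO(1)^3$ if $h=14$, and $V=\OO(2)^3\oplus\OO(1)^2$ if $h=16$.

\begin{prop}\label{smooth}
For very general $q$, every rank one module has $\Ext^2(E,E)=0$.
\end{prop}

\begin{proof}
A nonzero element of the dual space gives a section of $\fg^\vee(K_\Sigma)$ for $E^{\vee\vee}$. Its norm is a nonzero $\delta\in H^0(H)$. It generates a subfield of $D$, so
\begin{equation}\label{split}
D\text{ is split by the square root of }\delta\det q,\text{ for some }0\neq\delta\in H^0(H).
\end{equation}

Suppose that \eqref{split} holds for very general $q$. We claim that it then holds for every $q_0$ with $\det q_0\neq0$. Indeed, it holds over a finite extension $R$ of the local ring at $q_0$ of a general line through $q_0$. Enlarging $R$, we may scale $\delta$ to have nonzero reduction. At the generic point of the special fiber of $\Sigma_R$, both the Clifford algebra and the quadratic extension are unramified. The Brauer group of a regular scheme injects into that of its generic points, so the splitting specializes.

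It is thus enough to find one $q_0$ for which \eqref{split} fails. Write $V=V_3\oplus V_2$ with $V_2=\OO(1)^2$, and let $t$ be a linear form on $C$. Take $q_0=q_3\perp tq_2$, with $q_3$ and $q_2$ general forms on $V_3$ and $V_2$, valued in $W$ and $W(-1)$.

On the fiber $f_0=\{t=0\}$, the form $q_2$ is a general pencil of binary forms. The form $q_3$ is a general pencil of conics, subject for $h=14$ to one member containing a given line. So $\det q_2$ and $\det q_3$ restrict to squarefree forms of degrees two and three on $f_0$.

The residue of the Clifford invariant of $q_0$ along $f_0$ is the square class of $\det q_2$, which is nontrivial. Any nonzero $\delta$ restricts to a nonzero linear form on $f_0$, as $H-f$ is not effective. The quadratic extension in \eqref{split} is therefore unramified along $f_0$, with residual square class $\delta\det q_3\det q_2$. It can kill the residue only if $\delta\det q_3$ is a square on $f_0$. This is impossible.
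\end{proof}

So for very general $X$, the space $M$ of Corollary \ref{comp} is smooth and projective, with $4K_M\equiv\mu(\sigma)+\theta$. The class $\mu(\sigma)$ is nef for $h=16$, by Lemma \ref{nef}. It is pseudo-effective for $h=14$, by Lemma \ref{sigma}. Hence $K_M$ is pseudo-effective and $M$ is not uniruled. This proves Theorem \ref{main}(2).

\section{Height at Least Eighteen}

Now $H$ is big and base point free, and $M$ may be singular. Put $c=h^0(H)$. Fix $j$ so large that
\[
h^0(jH)\geq(8j+1)c
\]
and that $|jH|$ contains a smooth connected curve $\gamma\neq\Gamma$ of genus at least two. Then take $d\gg0$, and let $\tM\to M$ be a projective resolution.

\begin{prop}\label{key}
There is a torsion free quotient $\cQ$ of $T_{\tM}$ such that
\[
8jK_{\tM}-c_1(\cQ)\succeq j\mu(H).
\]
\end{prop}

\begin{proof}
Recall that $\cK_0$ is the trace free part of $\cK$. For $i=0$ and $i=j$, define sheaves on $\tM$ by
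\[
\cF_i=R^1\rho_*\cK_0(-iH),\qquad\mathcal T_i=R^2\rho_*\cK_0(-iH).
\]
No rank one module has a nonzero trace free map $E\to E(-iH)$. So $R\rho_*\cK_0(-iH)$ is locally a complex of bundles in degrees one and two, and $\cF_i$ is torsion free. By Corollary \ref{comp}, $\mathcal T_i$ is a torsion sheaf. Let $Z_i$ be the effective divisor given by its lengths in codimension one. Then
\begin{equation}\label{c1}
c_1(\cF_i)\equiv Z_i-\lambda-i\mu(H).
\end{equation}

The Kodaira-Spencer map $T_{\tM}\to\cF_0$ is generically an isomorphism. With Proposition \ref{canon} this gives
\begin{equation}\label{one}
K_{\tM}\succeq\lambda-Z_0\succeq\tfrac14\mu(H)-Z_0.
\end{equation}
The divisor $Z_0$ is the loss caused by the singularities of $M$.

We claim that $Z_j\geq(8j+1)Z_0$. Let $R$ be the local ring of a prime divisor of $\tM$, with uniformizer $\tau$. After an \'etale extension, we may assume that there is a family $\cE$ over $R$. By \eqref{norm}, $\mathcal T_0\otimes R$ is a sum of at most $c$ cyclic modules. Let $R/\tau^e$ be the longest, so that $Z_0$ has multiplicity at most $ce$.

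By relative Serre duality, the projection $\mathcal T_0\to R/\tau^e$ is a trace free map
\[
\phi:\cE/\tau^e\longrightarrow\cJ^{-1}\otimes\cE(K_\Sigma)/\tau^e
\]
which is nonzero modulo $\tau$. Multiply $\phi$ by a basis of $H^0(jH)$. The products are linearly independent modulo $\tau$, because the special fiber of $\cE$ is torsion free. By duality again, they define a surjection $\mathcal T_j\to(R/\tau^e)^{h^0(jH)}$. So $Z_j$ has multiplicity at least $(8j+1)ce$, proving the claim.

The equation of $\gamma$ defines a map $\cF_j\to\cF_0$. Its generic kernel is $H^0(\fg|_\gamma)$, which vanishes by Lemma \ref{restr}. Since $\cF_j$ is torsion free, the map is injective. Let $\cQ$ be the image of $T_{\tM}$ in $\cF_0/\cF_j$ modulo torsion. By \eqref{c1} and the claim,
\begin{equation}\label{two}
-c_1(\cQ)\succeq-c_1(\cF_0/\cF_j)\equiv Z_j-Z_0-j\mu(H)\succeq8jZ_0-j\mu(H).
\end{equation}
Add $8j$ times \eqref{one} to \eqref{two}.
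\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Suppose that $\tM$ is uniruled. A general free rational curve $B$ lies in the locus where $\cQ$ is locally free. It satisfies $K_{\tM}\cdot B<0$ and $c_1(\cQ)\cdot B\geq0$. As $\mu(H)$ is nef, this contradicts Proposition \ref{key}. So $\tM$ is not uniruled, and $K_{\tM}$ is pseudo-effective \cite{BDPP}.

Campana and P\u aun \cite{CP} proved that on a projective manifold with pseudo-effective canonical class, every torsion free quotient of the cotangent bundle has pseudo-effective determinant. For the quotient $\Omega_{\tM}/\cQ^\vee$, this says that $K_{\tM}+c_1(\cQ)\succeq0$. Adding this to Proposition \ref{key} gives
\[
(8j+1)K_{\tM}\succeq j\mu(H).
\]

It remains to see when $\mu(H)$ is big. If $w_2\geq5$, then $H-f$ is nef, so $\mu(H)$ is big by Lemmas \ref{nef} and \ref{big}. This covers every $X$ with $h\geq22$ and the general $X$ with $h=20$. If $h=18$, then $H\sim\sigma+f$. For general $X$ the curve $\Gamma$ is transverse to $\sigma$, and Lemmas \ref{big} and \ref{sigma} apply.
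\end{proof}

\section{Cubic Threefolds and Other Fano Threefolds}

\begin{proof}[Proof of Corollary \ref{cubic}]
Choose coordinates $y_0,y_1,z_0,z_1,z_2$ in which $\ell=\{z_0=z_1=z_2=0\}$ and $Q$ spans the plane $z_0=z_1=0$. The equation of $Y$ is $\sum z_iA_i$, with $A_i$ quadratic. Substitute $(z_0,z_1)=(t_0v,t_1v)$ and introduce a new variable $x$. The equations
\[
xv=A_2,\qquad xz_2=-(t_0A_0+t_1A_1)
\]
define a fibration $X$ with $V=\OO(2)\oplus\OO(1)^3\oplus\OO$ and $W=\OO(3)\oplus\OO(2)$. Its height is ten.

Let $s_0$ be the section on which only $x$ is nonzero. Its blowup is the blowup of $Y$ along $\ell$ and then along $Q$. Under this identification, $\tG\to\Gamma$ is the discriminant cover of the conic bundle obtained by projecting from $\ell$. For general $\ell$ the discriminant is smooth and the cover is connected \cite{Be}. So $X$ is nondegenerate.

The centers of these blowups are rational curves, so they identify $J(X)$ with $J(Y)$ compatibly with Abel-Jacobi maps. The curves in the statement correspond to a dense open subset of $\Sec_{e-1}(X)$, the zeros of $v$ being the points on $Q$. Apply Theorem \ref{main}(1).
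\end{proof}

To recognize nondegenerate fibrations we use the following test.

\begin{lem}\label{test}
If $\Gamma$ is smooth and connected and $\Hom(W,V)=0$, then $\tG$ is connected.
\end{lem}

\begin{proof}
The cover is given by the two-torsion line bundle $\eta$ on $\Gamma$ with resolution
\[
0\to V\otimes\det V(-3\xi)\xrightarrow{\ q\ }V^\vee\otimes\det V(-2\xi)\to\eta\to0.
\]
So $H^0(\eta)$ injects into $H^1(\Sigma,V\otimes\det V(-3\xi))=\Hom(W,V)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
For (1) and (2), take a very general complete intersection $X$ of one of the following types.
\[
\begin{array}{llc}
\text{ambient space}&\text{bidegrees}&h\\ \hline
\PP^1\times\PP^4&(1,2),(1,2)&20\\
\PP^1\times\PP^5&(1,1),(1,2),(0,2)&18\\
\PP^1\times\PP^6&(1,1),(1,1),(0,2),(0,2)&16
\end{array}
\]
These are the very general fibrations of the given heights \cite[\S4]{HT2}. They are nondegenerate by Bertini's theorem and Lemma \ref{test}. Eliminating the coordinates of $\PP^1$ maps $X$ onto a complete intersection $Y_0$ of type $(4)$, $(2,3)$ or $(2,2,2)$. A general section in $\Sec_d(X)$ maps to a curve of degree $d+2$.

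For (3), take $V=\OO(2m)\oplus\OO(m)^4$ and $W=\OO(3m)^2$, so that $h=12m\geq24$. Let $X$ be given by $xy_1=q_1$ and $xy_2=q_2$, with $q_i(t,y)$ general of bidegree $(m,2)$. Then $\Gamma$ is the discriminant of $\alpha_1q_1+\alpha_2q_2$ on the hyperplane $\alpha_1y_1+\alpha_2y_2=0$. It is smooth by Bertini's theorem and connected by ampleness, so $X$ is nondegenerate by Lemma \ref{test}. Eliminating $x$ maps $X$ to the hypersurface $Y_0=\{y_1q_2=y_2q_1\}$ of bidegree $(m,3)$.

In all cases $X\dashrightarrow Y_0$ is an open immersion outside finitely many curves, and a general free section avoids these curves. So a component $N$ of $\Sec_d(X)$ is birational to a component of the Hilbert scheme of $Y_0$, whose general member is a free curve in the smooth locus. At such a curve the relative Hilbert scheme is smooth over the parameter space of the threefolds.

Join $Y_0$ to a very general member $Y$ by a curve in that parameter space. After a base change we obtain a projective one-parameter family with irreducible general fiber. Its general fiber is a component of the space of free curves on a very general member, and its special fiber has a component birational to $N$.

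The plurigenera of a component of the special fiber are at most those of the general fiber \cite{Ta}. If the general fiber is uniruled, so is every component of the special fiber \cite[IV.1.8]{Ko}. The corollary now follows from parts (2) and (3) of Theorem \ref{main}.
\end{proof}

\end{document}
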